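# Logarithmic bounds for polynomial progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P\in\mathbb Z[y]$ be nonzero with $P(0)=0$. We show that a subset of $[N]$ with no nontrivial progression $x,x+P(y),\dots,x+kP(y)$ has size $O(N(\log N)^{-c})$. The same bound holds for every polynomial family whose pairwise differences share a degree and an order of vanishing at $0$. For an arbitrary family with zero constant terms we obtain the bound $O(N\exp(-c\sqrt{\log\log N}))$.

## 1. Introduction

Fix $t\ge2$ distinct polynomials $P_1,\dots,P_t\in\mathbb Z[y]$ vanishing at $0$. Call the configuration
$$x+P_1(y),\ \dots,\ x+P_t(y)$$
*nontrivial* if its terms are distinct. Write $r_{P_1,\dots,P_t}([N])$ for the maximal size of a subset of $[N]=\{1,\dots,N\}$ containing no nontrivial configuration. Bergelson and Leibman [BL] showed that this is $o(N)$, without a rate.

For arithmetic progressions, the work of Gowers [G1], Kelley and Meka [KM], and Leng, Sah and Sawhney [LSS2] was followed by OpenAI's bound $N\exp(-c(\log N)^c)$ for every length [O1]. Two-term polynomial patterns now have a power saving [O2]. Much less is known for longer nonlinear patterns. Prendiville [Pr] obtained $N(\log\log N)^{-c}$ for progressions whose difference is a perfect power. Families of distinct degrees were treated by Peluse and Prendiville [PP] and by Peluse [Pe], and Shao and Wang [SW] reached $N(\log N)^{-c}$ for them. See also [BGS].

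For the family $a_1P,\dots,a_tP$, Altman and Sawhney [AS, Theorem 1.1] proved the density bounds

- $\exp(-c(\log\log N)^c)$ if $t=3$ and $P'(0)\ne0$;
- $\exp(-c(\log\log\log N)^c)$ if $P'(0)\ne0$;
- $(\log\log\log N)^{-c}$ if $P'(0)=0$.

Krause, Mousavi, Tao and Teräväinen [KMTT] extended these to shifted primes. Inserting [O1] into the argument of [AS] brings the second bound level with the first, which is the size of the error term in their transference estimate. We obtain a power of $\log N$ in all three cases.

**Theorem 1.1.** *Let $P\in\mathbb Z[y]$ be nonzero with $P(0)=0$, and let $a_1,\dots,a_t$ be distinct integers. There is $c=c(P,\vec a)>0$ such that*
$$r_{a_1P,\dots,a_tP}([N])\ll_{P,\vec a}N(\log N)^{-c}.$$

Call a family *balanced* if the differences $P_i-P_j$ with $i\neq j$ all have the same degree and all have the same order of vanishing at $0$. Theorem 1.1 is a special case of the next result.

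**Theorem 1.2.** *For every balanced family there is $c>0$ such that $r_{P_1,\dots,P_t}([N])\ll N(\log N)^{-c}$.*

With a weaker bound, the hypothesis can be removed.

**Theorem 1.3.** *For all distinct $P_1,\dots,P_t\in\mathbb Z[y]$ vanishing at $0$, there is $c>0$ such that*
$$r_{P_1,\dots,P_t}([N])\ll N\exp\big(-c\sqrt{\log\log N}\big).$$

*Remark.* Theorem 1.3 implies the same bound in $\mathbb Z/N\mathbb Z$. This improves the density bound that [AS] obtain there for transferable patterns, and needs no transferability.

*Remark.* One expects a bound $N\exp(-c(\log N)^c)$ for every family. By Behrend's construction this shape would be optimal in Theorem 1.1 for $t\geq3$. We do not prove it: each of our density increments loses a power of the scale.

### 1.1. Proof outline

Consider $P(y)=y+y^2$. Pulling back by $(x_1,x_2)\mapsto x_1+x_2$ leads to the pattern $x+a_i(y,y^2)$ in the box $[M]\times[M^2]$. This pattern is preserved by the dilations $(x_1,x_2)\mapsto(bx_1,b^2x_2)$, so a density increment can be iterated, as in [Pr].

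We show that a pattern-free set of density $\alpha$ has, for some $K\ge1+c$, density $\sqrt K\alpha$ on a dilated box of scale $M^{K^{-O(1)}}$. This trade between gain and loss, which goes back to Heath-Brown [HB] and Szemerédi [Sz], yields a logarithmic bound. There are four steps.

1. The lifted pattern is controlled by a Gowers norm of the whole box, with polynomial bounds.
2. A chain of dense models gives a gain $K$ against a product of $K^{O(1)}$ nonnegative dual functions.
3. A comparison theorem replaces this product by one nonnegative nilsequence of dimension $K^{O(1)}$.
4. Simultaneous Diophantine approximation makes that nilsequence nearly constant on dilated boxes.

The third step is modelled on the shift-comparison theorem of [O1], and the strategy is theirs: use the Kelley–Meka method in degree one, and remove top-degree frequencies using the inverse theorem and Leng's equidistribution theorem. We need a version for unbounded functions, in which the dimension does not depend on $\alpha$, and we prove it in full. No result of [O1] is used.

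For unbalanced families the first step can fail. There we lift to the ring $\mathbb Z[\theta]$ and let $y$ be a polynomial. The ranges of $y,y^2,\dots$ then overlap, and the overlap contains a smaller copy of the ring. The box must now have rank $\alpha^{-O(1)}$, which accounts for the square root in Theorem 1.3.

### 1.2. Organization of the paper and notation

Section 2 proves the comparison theorem, and Section 3 turns it into density increments. Theorems 1.2 and 1.3 are proved in Sections 4 and 5. Appendix A collects the facts about nilsequences that we use.

The constants $C,c>0$ and all implied constants may depend on the polynomials and on fixed parameters $s,\eta$. They never depend on the rank $n$ of a box. The parameter $q$ always exceeds a large constant. A positive quantity is *controlled* if it is at most $\exp(q^{O(1)})$, and *noticeable* if its reciprocal is controlled.

## 2. A comparison theorem

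Throughout this section $N$ is prime, and $\mathbb Z/N\mathbb Z$ is identified with $[N]$. After stating the theorem, we treat convolutions in Section 2.1 and biased nilsequences in Section 2.2. Section 2.3 carries out the induction.

**Definition 2.1.** A nilsequence $\Phi(g(x)\Gamma)$ has *cost* $q$ if its dimension is at most $q$ and its complexity and Lipschitz norm are at most $e^q$. It is a *test* if $0\le\Phi\le1$. Tests of degree $0$ are constants.

Let $\mathcal C_0(q)$ consist of the constants in $[0,1]$. For $s\geq1$, let $\mathcal C_s(q)$ be the convex hull of the functions
$$x\mapsto T(x)\,\mathbb E_{h\in\mathbb Z/N\mathbb Z}\,J(x+h)D_h(x).\tag{2.1}$$
Here $T$ is a test of degree $s$ and cost $q$, the function $J:\mathbb Z/N\mathbb Z\to[0,1]$ is arbitrary, and $D_h\in\mathcal C_{s-1}(q)$.

These classes are nonnegative analogues of Tao's uniformly almost periodic functions [T]. They increase with $s$ and $q$. A product of $k$ members of $\mathcal C_s(q)$ lies in $\mathcal C_s((kq)^{O(1)})$: write the averaging variables as $h+h_1,\dots,h+h_k$, fix the $h_i$, and induct on $s$.

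**Definition 2.2.** A function $u\ge0$ is *$(s,q)$-tame* if
$$\mathbb E\,uD\le Q\,\mathbb ED+e^{-Q}\qquad\text{for all }Q\ge q\text{ and }D\in\mathcal C_s(Q).\tag{2.2}$$

Tameness is preserved by decreasing $u$ or $s$ and by increasing $q$. It implies $\mathbb Eu\le q+1$.

**Theorem 2.3.** *Fix $s\ge0$ and $0<\eta\le1$. Let $u$ be $(s,q)$-tame and let $0\le v\le1$, with both supported on $[N/3]$. Suppose that $D\in\mathcal C_s(q)$ satisfies*
$$\mathbb E\big(u-(1+\eta)^sv\big)D\ge e^{-q}.$$
*Then $\mathbb E(u-v)T$ is noticeable for some test $T$ of degree $s$ and cost $q^{O(1)}$.*

### 2.1. Convolutions

In this subsection convolution uses counting measure, and $\mu_A=1_A/|A|$. A Bohr set of rank $d\geq 1$ and radius $\rho\le2$ is a set
$$B=\{x:|e(\xi_ix/N)-1|\le\rho\text{ for }1\le i\le d\}.$$
It has at least $(\rho/2\pi)^dN$ elements. Write $B(\lambda)$ for the set with radius $\lambda\rho$. We call $B$ regular if $|B(1+\lambda)|=(1+O(d|\lambda|))|B|$ for $|\lambda|\le c/d$. Some $B(\lambda)$ with $1/2\le\lambda\le1$ is regular.

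We use the following case of Schoen and Sisask's almost-periodicity theorem [SS, Theorem 5.4].

**Theorem 2.4.** *Fix $\varepsilon>0$. Let $B$ be regular of rank $d$ and radius $\rho$, and let $\ell\ge2$. Suppose that nonempty sets $U,V,S$ satisfy $|V+B|\le e^\ell|V|$ and $|U|\le|S|\le e^\ell|U|$. Then there is a regular Bohr set $B^*\subseteq B$, of rank $d+O_\varepsilon(\ell^4)$ and radius $\gg_\varepsilon\rho d^{-2}e^{-\ell}$, such that for all $x\in B^*$,*
$$\big|\mathbb P_{a\in U,b\in V}(a-b+x\in S)-\mathbb P_{a\in U,b\in V}(a-b\in S)\big|\le\varepsilon.$$

Put $p=2\lceil q^3\rceil$ and $\tau=e^{-3p}$. All Bohr sets below are regular and have rank $q^{O(1)}$. For $B$ of rank $d$, let $B'$ be a regular $B(\lambda)$ with $\tau/2d\le\lambda\le\tau/d$. Iterating defines $B''$ and $B'''$. Let
$$\kappa_B=\mu_{B'}*\mu_{B'}*\mu_{B''}*\mu_{B''}.$$
Define $\kappa_B^*$ by replacing the last factor with $|B''|^{-1}$ times the indicator of $B''(1+4\tau/d)\setminus B''(1-4\tau/d)$. Then $\kappa_B^*$ has mass $O(\tau)$, and
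$$|\kappa_B(x+h)-\kappa_B(x)|\le\kappa_B^*(x)\quad\text{if $h$ is a sum of four elements of }B'''.\tag{2.3}$$

A *child* of $B$ is a regular Bohr subset of rank at most $d+p^9$, with radius at least $e^{-p^3}$ times that of $B$. A set of relative density $\alpha$ in a translate of $B$ is *$(\varepsilon,k)$-spread* if it has density at most $(1+\varepsilon)\alpha$ on every translate of every descendant of $B$ within $k$ generations.

The next lemma is the argument of Kelley and Meka [KM], in the Bohr set form of Bloom and Sisask [BS].

**Lemma 2.5.** *Fix $0<\varepsilon<1/10$. If $A_1,A_2\subseteq B$ are $(\varepsilon,3)$-spread with relative densities at least $e^{-p}$, then*
$$\big\||B|\,\mu_{A_1}*\mu_{A_2}-1\big\|_{L^p(\kappa_B)}\le e^{11}\varepsilon.$$

*Proof.* Let $A$ be either set, with relative density $\alpha$. Put $k=\lceil p/\varepsilon\rceil$ and $\varphi(x)=|A\cap(A+x)|/(\alpha^2|B|)$. We claim that $\|\varphi\|_{L^k(\kappa_B)}\le1+8\varepsilon$.

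Otherwise $\mathbb E_{a\in z+B',\,b\in B''}\,\varphi(a-b)^k>(1+8\varepsilon)^k$ for some $z$. Let $S$ be the part of $z+B'+B''$ on which $\varphi\ge1+4\varepsilon$. For $w\in(\mathbb Z/N\mathbb Z)^k$, let $U_w$ and $V_w$ be the intersections of $\bigcap_i(A+w_i)$ with $z+B'$ and with $B''$. For $a\in z+B'$ and $b\in B''$,
$$\sum_w1_{U_w}(a)1_{V_w}(b)=\big(\alpha^2|B|\varphi(a-b)\big)^k.$$
Sum this over $a,b$. Pairs with $a-b\notin S$ supply a proportion at most $e^{-p}$ of the total. At most $(2|B|)^k$ of the $V_w$ are nonempty, so the $w$ with $|U_w||V_w|\le(\alpha^2/4)^k|B'||B''|$ supply a proportion at most $2^{-k}$.

Hence some $U=U_w$ and $V=V_w$ have relative densities $e^{-O(p^2)}$ and satisfy $\mathbb P(a-b\in S)\ge1-\varepsilon$. Keeping the better half of $U$ ensures $|U|\le|S|\le2|B'|$. Theorem 2.4, applied with $B'''$, gives a child $B^*$ of $B''$ such that
$$\mathbb E_{a\in U,\,b\in V,\,x\in B^*}\,\varphi(a-b+x)\ge(1+4\varepsilon)(1-2\varepsilon)>1+\varepsilon.$$
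But spreadness bounds the mean of $\varphi$ on any translate of $B^*$ by $1+\varepsilon$. This proves the claim.

Let $f_i=\mu_{A_i}-\mu_B$ and $g_i=|B|\,f_i*f_i(-\,\cdot)$. On the support of $\kappa_B$, the function $\varphi$ for $A_i$ equals $1+g_i+O(\tau e^p)$. Both $g_i$ and $\kappa_B$ have nonnegative Fourier transforms, so all moments of $g_i$ against $\kappa_B$ are nonnegative. Therefore
$$\varepsilon^{-p}\sum\kappa_Bg_i^p\le\binom kp\sum\kappa_Bg_i^p\le\sum\kappa_B(1+g_i)^k\le e^{10p}.$$
Fourier expansion and Cauchy–Schwarz give
$$\sum\kappa_B\,(|B|f_1*f_2)^p\le\Big(\sum\kappa_Bg_1^p\Big)^{1/2}\Big(\sum\kappa_Bg_2^p\Big)^{1/2}.$$
Finally, $|B|\mu_{A_1}*\mu_{A_2}=1+|B|f_1*f_2+O(\tau e^p)$ on the support of $\kappa_B$. ∎

The decomposition in the next proof adapts an idea of Abboud, Fischer, Kelley, Lovett and Meka [AFKLM].

**Proposition 2.6.** *Let $u$ be $(1,q)$-tame, let $0\le v\le1$, and put $F=u-(1+\eta)v$. Suppose that $\sum F\cdot(1_{U_1}*1_{U_2})\ge e^{-q}N^2$ for some sets $U_1,U_2$. Then $\mathbb E(u-v)T$ is noticeable for some test $T$ of degree $1$ and cost $q^{O(1)}$.*

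*Proof.* Fix $\varepsilon>0$ small in terms of $\eta$. Every Bohr set that occurs will lie $q^{O(1)}$ generations below the whole group, so it has noticeable radius and density. Every relative density will be $e^{-O(q^2)}$.

Each function $N^{-1}1_U*1_V$ lies in $\mathcal C_1(q)$. If $NE$ is a controlled multiple of a member of $\mathcal C_1(q^{O(1)})$, then (2.2) with $Q=e^q/2$ gives
$$\sum(u+2)E\le e^q\sum E+\tau.\tag{2.4}$$
This applies to translates of $\kappa_B$ and $\kappa_B^*$, and to their products with the normalized convolutions used below. Note that $|F|\le u+2$.

A *spread pair* consists of sets $A_1,A_2$, contained in translates of Bohr sets $B_1,B_2$, such that:

- $A_1$ is $(\varepsilon^2,p^2)$-spread and $A_2$ is $(\varepsilon,3)$-spread;
- $B_2$ descends from $B_1'$ in at most $p^2/2$ generations.

Its *score* is $\sum F\cdot(\mu_{A_1}*\mu_{A_2})$. By (2.4), scores are at most $2e^q$.

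**Step 1: Extracting a spread pair.** Suppose that $|U_i|\le2\alpha_i|B|$, that $0\le\lambda\le4e^q$, and that for some $z$,
$$\sum_x(F(x)-\lambda)\,\kappa_B(x-z)\,(1_{U_1}*1_{U_2})(x)\ge e^{-2q}\alpha_1\alpha_2|B|.\tag{2.5}$$
We find a spread pair with score greater than $\lambda$ and relative densities at least $\beta_i=e^{-4q}\alpha_i$, lying $O(p^3)$ generations below $B$.

While the remaining part of $U_1$ has density at least $\beta_1$ on a translate of $B'''$, restrict it to that translate. Pass to denser restrictions until it is $(\varepsilon^2,p^2)$-spread, which takes $O(p)$ steps, and remove the resulting piece. For each such piece, with Bohr set $B_1$, decompose $U_2$ in the same way into $(\varepsilon,3)$-spread pieces. This time start from translates of $B_1'$ and use the threshold $\beta_2$.

By (2.3), each remainder $R$ of $U_i$ satisfies $1_R*\kappa_B\le2\beta_i$. The remainders therefore contribute at most $8e^{-4q}\alpha_1\alpha_2|B|$ to $\sum_x\kappa_B(x-z)(1_{U_1}*1_{U_2})(x)$. By (2.4), discarding them changes (2.5) by $O(e^{-3q}\alpha_1\alpha_2|B|)$.

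On the sumset of each pair of pieces, replace $\kappa_B(x-z)$ by one of its values there. By (2.3) and (2.4), the total change is $O(e^q\tau|B|)$. The sum stays positive, so some pair has score greater than $\lambda$.

**Step 2: A pair whose score cannot be doubled.** The hypothesis gives (2.5) with $B$ the whole group, $\alpha_i=1$ and $\lambda=e^{-q}/2$. This produces a first spread pair.

Given a spread pair with score $\sigma$ and relative densities $\alpha_i$, translate the sets and $F$ so that $A_i\subseteq B_i$. This does not affect (2.4) for convolutions. Write
$$\phi=\mu_{A_1}*\mu_{A_2},\qquad\kappa=\kappa_{B_2},\qquad S(z)=\sum_xF(x)\kappa(x-z)\phi(x).$$
The value $S(z)$ involves only $U_1=A_1\cap(z+B_2+\operatorname{supp}\kappa)$, which has size at most $2\alpha_1|B_2|$. Spreadness also gives $\phi*\kappa\le2/|B_1|$. So if $S(z)>5\sigma/|B_1|$, then (2.5) holds with $B=B_2$, $U_2=A_2$ and $\lambda=2\sigma$, and Step 1 doubles the score.

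This can happen only $O(q)$ times. We reach a pair with $\sigma\ge e^{-q}/2$ and $S(z)\le5\sigma/|B_1|$ for every $z$.

**Step 3: Conclusion.** We have $\sum_zS(z)=\sigma$. The sum is supported on $B_1+B_2+\operatorname{supp}\kappa$, which has size $(1+O(\tau))|B_1|$. Over this set, the densities of $A_1$ on $z+B_2$ sum to $\alpha_1|B_1|$, and each is at most $(1+\varepsilon^2)\alpha_1$. So at most $2\varepsilon|B_1|$ of them are below $(1-\varepsilon)\alpha_1$.

Consequently some $z$ has both $S(z)\ge\sigma/(2|B_1|)$ and density at least $(1-\varepsilon)\alpha_1$. The set $(A_1-z)\cap B_2$ is then $(2\varepsilon,3)$-spread in $B_2$. Put $w(x)=|B_1|\phi(z+x)$. Lemma 2.5 and the regularity of $B_2$ give
$$\|w-1\|_{L^p(\kappa)}\le\eta/100.$$
Thus $w\ge1-\eta/4$ outside a set of $\kappa$-measure $e^{-p}$. We also have
$$w\le1+\eta/4+2\Big(\frac{w}{1+\eta/4}\Big)^p,$$
and the last term has $\kappa$-mean at most $e^{-cp}$. Apply the lower bound to $v$, and the upper bound with (2.4) to $u$. Since $(1+\eta)(1-\eta/4)\ge1+\eta/4$, we get
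$$\sum_x(u-v)(z+x)\kappa(x)\ge\sigma/4.$$

Let $d$ be the rank of $B_2$, and choose a test $T$ of degree $1$ and cost $q^{O(1)}$ between the indicators of $B_2''$ and $B_2''(1+\tau/d)$. Replacing the last factor of $\kappa$ by $T/|B_2''|$ changes $\kappa$ by at most $\kappa^*_{B_2}$. By (2.4) and averaging, some translate of $T$ satisfies $\sum(u-v)T\ge\sigma|B_2''|/8$. ∎

### 2.2. Biased nilsequences

We use the coordinates of Appendix A, in which $G=\mathbb R^D$ and $\Gamma=\mathbb Z^D$. The next lemma says that if a nilsequence with a central frequency is biased, then the corresponding central coordinate is determined by the other coordinates.

**Lemma 2.7.** *Let $\Phi(g(x)\Gamma)$ have bounded degree and cost $q$. Suppose that $|\mathbb E_{x\in[N]}\Phi(g(x)\Gamma)|\ge e^{-q}$, where $N\ge\exp(q^C)$ is any integer. Let $Z$ be a connected central subgroup and $\xi$ a linear form on $Z$, both rational of controlled height, such that $\Phi(zy)=e(\xi(z))\Phi(y)$ for $z\in Z$.*

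*For each controlled positive integer $k$ there is a controlled positive integer $m$ with the following property. Suppose that $x,x'\in[N]$ and $0<\rho<1$ satisfy $x\equiv x'\pmod m$, $|x-x'|\le\rho N$ and*
$$g(x')=z\,w\,g(x)\,\lambda,\qquad z\in Z,\quad|w|\le\rho,\quad\lambda\in m\mathbb Z^D.$$
*Then $\xi(z)$ is within $m\rho$ of $k\mathbb Z$.*

*Proof.* Call a polynomial map to $\mathbb R^D$ *slow* if it has controlled coefficients as a polynomial in $x/N$. Call it *rational* if its coefficients have a controlled common denominator. Both properties survive boundedly many group operations.

**Step 1: Factorization.** We show that $g=\epsilon g'\gamma$, where $\epsilon$ is slow, $\gamma$ is rational, and $g'$ takes values in a connected rational subgroup $H$ of controlled height with $\xi(H\cap Z)=0$. We induct on the step $j$ of $G$. The case of the trivial group is clear.

Fourier expand $\Phi$ along the last term $G_{(j)}$ of the lower central series, and keep a component with noticeable mean. It has a frequency $\zeta$ on $G_{(j)}$, and it still has frequency $\xi$ on $Z$.

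Theorem A.2 gives horizontal characters whose compositions with $g$ are sums of a slow and a rational polynomial. Lift these two parts by a rational linear section. This gives $g=\epsilon_1g_1\gamma_1$, with $g_1$ in the common kernel $H_1$ of the characters and $\zeta((H_1)_{(j)})=0$.

Split $[N]$ into progressions of noticeable density on which $\gamma_1\Gamma$ is constant and $\epsilon_1$ is nearly constant. On one of them, a function $\Phi_1(y)=\Phi(\epsilon_0y\gamma_0\Gamma)$ on $H_1$ has noticeable mean along $g_1$. This function is invariant under $(H_1)_{(j)}$ and under a lattice of controlled index. It therefore descends to a nilmanifold of $\bar G=H_1/(H_1)_{(j)}$, which has smaller step. Since $\Phi_1\ne0$, the form $\xi$ descends to the image of $Z\cap H_1$.

Apply the inductive hypothesis in $\bar G$ on this progression. The resulting factorization is an identity of polynomials, so it extends to $[N]$, and its outer factors remain slow and rational. Lift them to $H_1$ by a rational linear section. The preimage of the subgroup found in $\bar G$ is the required $H$.

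**Step 2: Near returns.** Extend $\xi$ to a rational linear form on $\mathbb R^D$ of controlled height that vanishes on $H$. Choose a controlled $m'$ with $\xi(m'\mathbb Z^D)\subseteq k\mathbb Z$. For a suitable controlled $m$, the hypothesis gives
$$g'(x')=z\,w'g'(x)\lambda',$$
where $w'=\epsilon(x')^{-1}w\,\epsilon(x)$ has size at most a controlled multiple of $\rho$, and $\lambda'=\gamma(x)\lambda\gamma(x')^{-1}\in m'\mathbb Z^D$.

Reduce $g'(x),g'(x'),z$ modulo $m'\mathbb Z^D$ to controlled elements $a,a'\in H$ and $z_0\in Z$. Then $z_0^{-1}a^{-1}w'^{-1}a'\in m'\mathbb Z^D$. As a vector, this element differs from $(a^{-1}a')-z_0$ by at most a controlled multiple of $\rho$. Apply $\xi$, and replace $m$ by a large controlled multiple. ∎

### 2.3. Lowering the degree and completing the proof

**Proposition 2.8.** *Let $1\le j<s$ and $N\ge\exp(q^C)$. Let $u$ be $(s,q)$-tame, let $F$ be real and supported on $[N/3]$ with $|F|\le u+2$, and let $J:\mathbb Z/N\mathbb Z\to[0,1]$. Suppose that for at least $e^{-q}N$ values of $h$ there is a test $T_h$ of degree $j$ and cost $q$ with*
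$$\mathbb E_xF(x)J(x+h)T_h(x)\ge e^{-q}.$$
*Then there are a test $A$ of degree $s$ and a function $J':\mathbb Z/N\mathbb Z\to[0,1]$ such that, for a noticeable proportion of $h$,*
$$\mathbb E_xF(x)A(x)J'(x+h)T'_h(x)$$
*is noticeable for some test $T'_h$ of degree $j-1$. All these tests have cost $q^{O(1)}$.*

*Proof.* We regard $x$ and $h$ as integers in $[N]$.

**Step 1: Discarding inactive frequencies.** Write $T_h(x)=\Phi_h(g_h(x)\Gamma_h)$ on $G_h/\Gamma_h$. Let $Z_h$ be the $j$th group of the filtration, which is central. Fourier expansion along $Z_h$ gives
$$T_h=\sum_\xi\chi_{h,\xi}+O(e^{-2q}),$$
with at most $R$ terms, where $R$ is controlled. Call $\xi$ *active* if $|\mathbb E_xF(x)J(x+h)\chi_{h,\xi}(x)|\ge e^{-2q}/R$.

Let $\bar\Phi_h$ be the average of $\Phi_h$ over the subtorus corresponding to the common real kernel of the active frequencies. It takes values in $[0,1]$, and only inactive terms have been removed. Since $\mathbb E|F|\le2q$,
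$$\mathbb E_xF(x)J(x+h)\bar\Phi_h(g_h(x)\Gamma_h)\ge e^{-q}/2.\tag{2.6}$$

**Step 2: Accounting for the active frequencies.** Let $\psi,\psi'$ be $1$-bounded nilsequences of degree $j+1$ and cost $q^{O(1)}$. Say that they *explain* $(h,\xi)$ if $|\mathbb E_x\psi(x)\psi'(x+h)\chi_{h,\xi}(x)|$ is noticeable. Suppose that an active $\xi_h$ is chosen for at least $e^{-q}N/2$ values of $h$. We claim that one pair $(\psi,\psi')$ explains a noticeable proportion of the $(h,\xi_h)$, with bounds uniform in the choice.

Let $\chi_h$ be the real part of a suitable unimodular multiple of $\chi_{h,\xi_h}$, and put $\chi_h=0$ for the other $h$. Then $\mathbb EFW$ is noticeable, where
$$W(x)=\mathbb E_hJ(x+h)\chi_h(x).$$

We first show that $\mathbb EW^2$ is noticeable. There is a noticeable $\beta\le e^{-q}$ with $\mathbb E(u+2)1_{|W|\ge3\beta}\ge\beta$. Put $k=\lceil\beta^{-3}\rceil$. Let $E(x)$ be the probability that the mean of $k$ independent signs, each with expectation $W(x)$, has modulus at least $2\beta$. By Hoeffding's inequality, $E\ge1/2$ where $|W|\ge3\beta$, and $E\le2e^{-1/(2\beta)}$ where $|W|\le\beta$. The identity
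$$\frac{1\pm W(x)}2=\mathbb E_hJ(x+h)\frac{1\pm\chi_h(x)}2+\frac{1-\mathbb EJ}2$$
shows that $4^{-k}E\in\mathcal C_s(Q)$ for some $Q$ with $2k\le Q\le\beta^{-O(1)}$. Tameness now gives $\mathbb EE\ge\beta^{O(1)}$, and hence $\mathbb EW^2\ge\beta^{O(1)}$.

Next we use the stashing argument of Manners [Ma], as in [AS]. The average $\mathbb E_{h,x}W(x)J(x+h)\chi_h(x)$ is noticeable. By the converse part of Theorem A.1, $\|W\cdot J(\cdot+h)\|_{U^{j+1}}$ is noticeable for a noticeable proportion of $h$. The Gowers–Cauchy–Schwarz inequality then shows that $\|W\|_{U^{j+2}}$ is noticeable. By Theorem A.1, $W$ correlates with a nilsequence $\psi$ of degree $j+1$, which we may take to be real. That is, $\mathbb E_{h,x}\psi(x)J(x+h)\chi_h(x)$ is noticeable.

It follows that $z\mapsto\mathbb E_h(1_{[N]}\psi\chi_h)(z-h)$ has noticeable $L^2$ norm on $[2N]$. The same argument for this function replaces $J$ by a real nilsequence $\psi'$. This proves the claim.

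The number of active pairs $(h,\xi)$ is at most $RN$. Repeated use of the claim therefore gives a list of pairs $(\psi,\psi')$, of controlled length, that explains all active frequencies for at least $e^{-q}N/2$ of the original values of $h$.

**Step 3: Separating the variables.** For each such $h$, choose active frequencies $\xi_1,\dots,\xi_r$ forming a basis for the span of the active frequencies. Then $r\le q$. After restricting to a noticeable proportion of $h$, the tuple of pairs explaining them is independent of $h$. Let $a(x)$ be the product of the polynomial sequences underlying the $\psi$'s in this tuple, and let $b(x)$ be the corresponding product for the $\psi'$'s.

By Cramer's rule there is a controlled $k$ with $k\mathbb Z^r\subseteq(\xi_1,\dots,\xi_r)(Z_h\cap\Gamma_h)$. Apply Lemma 2.7 to the sequence $(g_h(x),a(x),b(x+h))$, the central subgroup $Z_h$, and each $\xi_i$. Let $m$ be the product of the resulting integers. We may assume that it too is independent of $h$.

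Replace the lattices by their multiples by $m$, and take $\rho$ noticeable but sufficiently small. Suppose that $x\equiv x'\pmod m$, and that $x,x'$ give $\rho$-close values of each of
$$x/N,\qquad a(x),\qquad b(x+h),\qquad g_h(x)\bmod Z_h.$$
Then $g_h(x')=z\,w\,g_h(x)\lambda$ as in the lemma, and every $\xi_i(z)$ is close to $k\mathbb Z$. Thus $z$ is close to $\bigcap_i\ker\xi_i+(Z_h\cap\Gamma_h)$, a group that leaves $\bar\Phi_h$ invariant. The values of $\bar\Phi_h(g_h(\cdot)\Gamma_h)$ at $x$ and $x'$ therefore differ by at most $e^{-2q}$.

Take Lipschitz partitions of unity of diameter $\rho$ for three sets of data: $(x/2N,x/m,a(x))$, then $b(x+h)$, then $g_h(x)\bmod Z_h$. We obtain
$$\bar\Phi_h(g_h(x)\Gamma_h)=\sum_{i_1,i_2,i_3}c_{h,i_1,i_2,i_3}\,A_{i_1}(x)B_{i_2}(x+h)T'_{h,i_3}(x)+O(e^{-2q}).$$
The number of terms is controlled, the coefficients lie in $[0,1]$, and $T'_{h,i_3}$ has degree $j-1$. By (2.6), one term has noticeable positive correlation. Pigeonhole so that $i_1,i_2$ are independent of $h$, and so that $h$ lies in an interval of length $N/3$. For $x\in[N/3]$, the integers $x+h$ then lie in an interval shorter than $N$. So $JB_{i_2}$ defines the required function $J'$ on $\mathbb Z/N\mathbb Z$. ∎

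*Proof of Theorem 2.3.* The case $s=0$ is trivial. Let $s\ge1$. If $N$ is controlled, take $T$ to be the indicator of a point at which $u-v\ge e^{-q}$. So assume $N\ge\exp(q^C)$.

By convexity we may assume that $D$ has the form (2.1), and we absorb its factor $T$ into $u$ and $v$. Since $\mathbb Eu\le q+1$, the average
$$\mathbb E_x\big(u-(1+\eta)^sv\big)(x)J(x+h)D_h(x)$$
is noticeable for a noticeable proportion of $h$. Apply the inductive hypothesis to $uJ(\cdot+h)/(1+\eta)$ and $vJ(\cdot+h)$. With $F=u-(1+\eta)v$, this gives tests $T_h$ of degree $s-1$ for which $\mathbb E_xF(x)J(x+h)T_h(x)$ is noticeable.

Apply Proposition 2.8 for $j=s-1,\dots,1$. We obtain a test $A$, a function $J'$ and a set $S$ for which
$$\mathbb E_{x,h}F(x)A(x)J'(x+h)1_S(h)$$
is noticeable. Replace $J'$ by the indicator of a suitable level set, and apply Proposition 2.6 to $uA$ and $vA$. The product of the tests obtained is the one required. The parameter $q$ has been raised to a fixed power only $O(1)$ times. ∎

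## 3. Density increments on boxes

This section turns a shortage of configurations into a density increment. For a positive integer $M$, put
$$X_n(M)=[M]\times[M^2]\times\dots\times[M^n].$$
A *sub-box of scale $L$* is the image of $X_n(L)$ under a map $x\mapsto x_0+(bx_1,b^2x_2,\dots,b^nx_n)$, where $b$ is a positive integer.

### 3.1. Making a test constant

We need Schmidt's recurrence theorem with the explicit dependence proved by Lyall and Magyar [LM, Appendix B]. There is an absolute constant $C$ with the following property. For $0<\varepsilon\le1/2$ and real polynomials $Q_1,\dots,Q_\ell$ of degree at most $k$ vanishing at $0$, some positive integer $b$ satisfies
$$b\le\varepsilon^{-(2k\ell)^C},\qquad\max_i\|Q_i(b)\|_{\mathbb R/\mathbb Z}\le\varepsilon.\tag{3.1}$$
The dependence on $k$ matters only for Theorem 1.3. The next lemma is a version for boxes of [LSS2, Lemma 2.1].

**Lemma 3.1.** *Let $T$ be a test of bounded degree and cost $q\ge n$, and let $\iota:\mathbb Z^n\to\mathbb Z$ be linear. Suppose that $\log M\ge q^{2C}$, and put $L=M^{q^{-C}}$. Up to an error $O(1/L)$ in total variation, the uniform measure on $X_n(M)$ is an average of uniform measures on sub-boxes contained in it. Each of these has scale at least $L$, and $T\circ\iota$ varies by $O(1/L)$ on it.*

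*Proof.* Consider a function $\Phi(g(x)\Gamma)$, with $g$ polynomial of bounded degree on $\mathbb Z^n$. Choose a surjection $\pi:G\to\mathbb R^{D'}$ with kernel $[G,G]$, and a controlled linear section of $\pi$ taking $\mathbb Z^{D'}$ into $\Gamma$. Let $e$ be the degree of $\pi\circ g$.

Suppose that $e\ge1$. The degree-$e$ part of $\pi\circ g$ has $q^{O(1)}$ coefficients. Passing to a sub-box multiplies each of them by a power $b^k$ with $1\le k\le ne$, whatever $x_0$ is. By (3.1), there are $b,M'\le M^{1/4}$ with $\log M'\ge q^{-O(1)}\log M$ such that all these products are within $M'^{-ne-2}$ of integers.

Choose $x_0$ uniformly in $X_n(M)$. The resulting sub-boxes of scale $M'$ reproduce the uniform measure, and lie in $X_n(M)$, up to errors $O(M^{-1/2})$. On each one, lift the small and integral parts of the degree-$e$ terms. This gives $g=\epsilon g_1\gamma$, where $\gamma$ takes values in $\Gamma$ and $\deg(\pi\circ g_1)<e$. Moreover $\Phi(g\Gamma)=\Phi(g_1\Gamma)+O(1/M')$.

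If $e=0$, write $g=ag_1\lambda$ with $a$ a controlled constant, $\lambda\in\Gamma$, and $g_1$ taking values in $[G,G]$. Continue with $\Phi(a\,\cdot)$ on $[G,G]$, which has smaller step. After $O(1)$ operations of these two kinds the group is trivial. ∎

### 3.2. From cube functions to sub-boxes

Fix $s\ge1$, and let $H_n(M)=\prod_{j\le n}[2M^j]$. A *cube function* on $X_n(M)$ is a function
$$E(x)=\mathbb E_{h_1,\dots,h_s\in H_n(M)}\prod_{\omega\in\{0,1\}^s\setminus\{0\}}J_\omega(x+\omega\cdot h),\qquad J_\omega:\mathbb Z^n\to[0,1].\tag{3.2}$$
By telescoping, $1-E$ is a sum of fewer than $2^s$ cube functions. Put $K_0=1+1/(10t)$.

**Proposition 3.2.** *Let $A\subseteq X=X_n(M)$, let $0<\alpha\le1$, and let $r\ge K\ge K_0$. Suppose that $\log M\ge(nr/\alpha)^C$ and that cube functions $E_1,\dots,E_r$ satisfy*
$$\mathbb E_X(\alpha^{-1}1_A-K)E_1\cdots E_r\ge2^{-(s+3)r}.$$
*Then, for some $K'\ge K$, the set $A$ has density at least $\sqrt{K'}\alpha$ on a sub-box of scale $L$, where $\log L\ge(nrK')^{-C}\log M$.*

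*Proof.* Let $\iota(x)=\sum b_jx_j$, where $b_1=1$ and $b_{j+1}=(2s+2)M^jb_j$. This map is injective on $\prod[(2s+1)M^j]$. Choose a prime $N\in[3b_{n+1},6b_{n+1}]$, so that $N\le e^{O(n)}|X|$ and $\iota(X)\subseteq[N/3]$. Put $\nu=\alpha^{-1}1_{\iota(A)}$ and $v=1_{\iota(X)}$.

Under $\iota$, a cube function becomes $e^{O(n)}$ times an average over $(\mathbb Z/N\mathbb Z)^s$ with weights $1_{\iota(H_n(M))}(h_i)$. Fixing $h_s$ and inducting on $s$ shows that this average has the form (2.1), with all tests equal to $1$. Hence, for some $q_0=O(nr)$ with $q_0\geq nr$, there is $D\in\mathcal C_s(q_0)$ such that
$$\mathbb E(\nu-Kv)D\ge e^{-q_0}.$$

If $\nu$ is $(s,q_0)$-tame, put $K'=K$ and $q=2q_0$. Otherwise, note that (2.2) holds for $\nu$ whenever $Q\ge1/\alpha$. So there is $K'\in[q_0,1/\alpha]$ such that (2.2) fails at $Q=K'$ while $\nu$ is $(s,2K')$-tame. In this case replace $D$ by a witness to the failure, and put $q=2K'$. In both cases $\nu$ is $(s,q)$-tame, $K\le K'\le q$, and
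$$\mathbb E(\nu-K'v)D\ge e^{-q/2}.$$

Define $\eta$ by $(1+\eta)^{2s}=K_0$, and apply Theorem 2.3 to $u=(1+\eta)^s\nu/K'\le\nu$. We obtain a test $T$ of cost $q^{O(1)}$ with
$$\mathbb E_X\big(1_A-\sqrt{K'}\alpha\big)\,T\circ\iota\ge\alpha\exp(-q^{O(1)}).$$
Now apply Lemma 3.1. Its errors are negligible by the assumption on $M$, so $1_A-\sqrt{K'}\alpha$ has positive mean on some sub-box. ∎

### 3.3. A chain of dense models

Let $X$ be a finite set. Let $x_1,\dots,x_t$ be random points which all lie in $X$ with probability at least $0.9$, and which satisfy $\mathbb P(x_i=x)\le1/|X|$ for all $x$. For real functions supported on $X$, put $\Lambda(f_1,\dots,f_t)=\mathbb E\prod f_i(x_i)$ and $\Lambda(f)=\Lambda(f,\dots,f)$.

Let $\mathcal E_1\subseteq\mathcal E_2\subseteq\cdots$ be nonempty families of functions $X\to[0,1]$. We say that they *control $\Lambda$ at level $\varepsilon$* if the following holds, with a fixed constant $C_1$. Whenever $|f_i|\le1$ for all $i$ and $|\Lambda(f_1,\dots,f_t)|\ge\varepsilon$, each $f_i$ satisfies $|\mathbb E_Xf_iE|\ge1/r$ for some $r\le\varepsilon^{-C_1}$ and $E\in\mathcal E_r$.

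The next lemma iterates the minimax proof of the dense model theorem [G2, RTTV].

**Lemma 3.3.** *Let $A\subseteq X$ have density $\alpha>0$, with $\Lambda(1_A)\le\alpha^t/2$. Suppose that control holds for $(\alpha/2)^{10t}\le\varepsilon\le1/2$. Then there are $K\in[K_0,2/\alpha]$, an integer $r$ with $K\le r\le K^C$, and functions $E_1,\dots,E_r\in\mathcal E_r\cup(1-\mathcal E_r)$, such that*
$$\mathbb E_X(\alpha^{-1}1_A-K)E_1\cdots E_r\ge4^{-r}.$$

*Proof.* Let $\mathcal T_r$ be the convex hull of the functions
$$\sum_{\sigma\in\{0,1\}^r}c_\sigma\prod_{i=1}^rE_i^{\sigma_i}(1-E_i)^{1-\sigma_i},\qquad c_\sigma\in[0,1],\quad E_i\in\mathcal E_r.$$
These are the acceptance probabilities of procedures that toss $r$ coins with biases $E_i(x)$.

For $j\ge1$ put $K_j=2^{4^j}$. For $j\ge0$ put $r_j=K_{j+1}^{C_2}$, where $C_2$ is a large integer. Let $J\ge1$ be minimal with $K_J\ge1/\alpha$. Starting from $g_J=\alpha^{-1}1_A$, try to choose $g_j:X\to[0,K_j]$, for $j=J-1,\dots,0$, so that
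$$|\mathbb E(g_{j+1}-g_j)T|\le1/r_j\qquad\text{for all }T\in\mathcal T_{r_j}.\tag{3.3}$$

Suppose that every choice succeeds. Telescoping and control at level $K_{j+1}^{-t-1}/t$ give $|\Lambda(g_{j+1})-\Lambda(g_j)|\le1/K_{j+1}$. Taking $T=1$ gives $\mathbb E(1-g_0)_+\le K_0-\mathbb Eg_0\le1/(5t)$. Hence $\Lambda(g_0)\ge0.7$ and $\Lambda(g_J)\ge0.6$, a contradiction.

So the choice fails at some $j$. By the minimax theorem, there is a convex combination $\phi$ of members of $\pm\mathcal T_{r_j}$ with $\mathbb E(g_{j+1}-g)\phi\ge1/r_j$ for all $g:X\to[0,K_j]$. Taking $g=K_j1_{\phi>0}$ yields
$$\mathbb E(g_{j+1}-K_j)\phi_+\ge1/r_j.$$

With $r_j$ coin tosses one can generate a $\{0,\pm1\}$-valued variable of mean $\phi(x)$. Let $T(x)$ be the expected positive part of the mean of $r_j^3$ independent copies. Then $T\in\mathcal T_{r_{j+1}}$, because $r_{j+1}=r_j^4$, and $|T-\phi_+|\le r_j^{-3/2}$. Using (3.3) at the indices above $j$, we get $\mathbb E(g_J-K_j)T\ge1/(2r_j)$. One of the products making up $T$ now satisfies the conclusion, with $K=K_j$ and $r=r_{j+1}$. ∎

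## 4. Balanced families

We prove Theorem 1.2. We first lift the pattern to a box, then establish Gowers norm control, and finally iterate.

### 4.1. Lifting the pattern

Let the differences $P_i-P_{i'}$ have degree $d_0$ and order of vanishing $e$. Put $d=d_0^2$ and $\varphi(y)=B(y+\dots+y^{d_0})$.

For $e\le j\le d$, the coefficient of $y^j$ in $(P_i-P_{i'})(\varphi(y))$ is a nonzero polynomial in $B$. Indeed, it has a term in $B^e$ if $j\le ed_0$, and a term in $B^{d_0}$ if $j\ge d_0$. Fix an integer $B$ so large that none of these coefficients vanishes, and that the $P_i(\varphi(y))$ are distinct for all $y\ge1$. Write
$$P_i(\varphi(y))-P_1(\varphi(y))=\sum_{j=e}^dc_{ij}y^j.$$
Put $c_{ij}=i-1$ for $j<e$, and define $\gamma_i(y)=(c_{i1}y,c_{i2}y^2,\dots,c_{id}y^d)$. Then $\gamma_1=0$, and for each $j$ the integers $c_{1j},\dots,c_{tj}$ are distinct.

Call a subset of $X_d(M)$ *free* if it contains no configuration $x+\gamma_1(y),\dots,x+\gamma_t(y)$ with $y\ge1$. Freeness is preserved by restricting to a sub-box and rescaling. If $A\subseteq[N]$ has no nontrivial configuration, then its preimage under $x\mapsto x_0+x_e+\dots+x_d$ is free for every $x_0\in\mathbb Z$.

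### 4.2. Gowers norm control

Let $R=\lfloor cM\rfloor$ with $c$ small and fixed. On $G=\prod_{j\le d}\mathbb Z/2M^j\mathbb Z$, define
$$\Lambda_G(f_1,\dots,f_t)=\mathbb E_{x\in G,\,y\in[R]}\prod_if_i(x+\gamma_i(y)).$$
For a real function $f$ and probability measures $\mu_1,\dots,\mu_a$, the box norm is given by
$$\|f\|_{\mu_1,\dots,\mu_a}^{2^a}=\mathbb E_x\,\mathbb E_{h_l^0,h_l^1\sim\mu_l}\prod_{\omega\in\{0,1\}^a}f\Big(x+\sum_lh_l^{\omega_l}\Big).$$
Let $Z\le G$ be the subgroup generated by the last basis vector $e_d$. Write $\|f\|_{Z^a,G^b}$ when $a$ of the measures are uniform on $Z$ and $b$ are uniform on $G$.

We use the following case of the theorem of Kravitz, Kuca and Leng [KKL, Theorem 1.1], applied to periodic functions on large cubes. Suppose that the $f_i$ are $1$-bounded, that $|\Lambda_G(f_1,\dots,f_t)|\ge\varepsilon$ with $\varepsilon\le1/2$, and that $M\ge\varepsilon^{-C}$. Then each $f_i$ has box norm at least $\varepsilon^C$ for $O(1)$ measures. Each measure is uniform on a progression $\beta\cdot\{-R^d,\dots,R^d\}$, where $\beta$ is the leading coefficient of some $\gamma_{i'}-\gamma_i$ with $i'\ne i$.

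Here every $\beta$ is a nonzero multiple of $e_d$, so each measure is at most $O(1)$ times the uniform measure on $Z$. We may assume that there are at least two measures. The average with one pair $h_l^0,h_l^1$ fixed is then nonnegative, so the measures can be enlarged one at a time. This gives
$$\|f_i\|_{Z^a}\ge\varepsilon^{O(1)}\qquad\text{for some }a=O(1).\tag{4.1}$$

We exchange the copies of $Z$ for copies of $G$. The argument uses the dual–difference interchange of [PP, Pe], in the manner of the seminorm smoothing of Frantzikinakis and Kuca [FK].

**Lemma 4.1.** *There is $s=O(1)$ such that, under the same assumptions on real $f_1,\dots,f_t$, we have $\|f_i\|_{U^s(G)}\ge\varepsilon^{O(1)}$ for every $i$.*

*Proof.* We induct on $d$, the case $d=0$ being trivial. For each nonempty $I\subseteq[t]$, we prove the conclusion for $i\in I$ under the assumption that $f_l$ is $Z$-invariant for $l\notin I$. We do this by induction on $|I|$. The lemma is the case $I=[t]$.

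If $I=\{i\}$, we may replace $f_i$ by its average along $Z$, which does not increase its Gowers norms. The form then descends to $G/Z$, and the induction on $d$ applies.

Let $|I|\ge2$. Suppose we know that, for all such tuples, $\|f_i\|_{Z^a,G^b}\ge\varepsilon^{O(1)}$ for every $i\in I$, where $a\ge1$. By (4.1) this holds initially with $b=0$. It suffices to deduce the same statement for $a-1$ and some $b'=O(1)$.

Fix distinct $i,k\in I$. Put $F_y(x)=\prod_{l\ne k}f_l(x+\gamma_l(y)-\gamma_k(y))$ and $D=\mathbb E_yF_y$. By Cauchy–Schwarz, replacing $f_k$ by $D$ leaves $\Lambda_G$ at least $\varepsilon^2$. Hence $\|D\|_{Z^a,G^b}\ge\varepsilon^{O(1)}$. This means that
$$\mathbb E_{h\in Z^{a-1}\times G^b}\,\mathbb E_x\,w_h(x)\prod_\omega D(x+\omega\cdot h)\ge\varepsilon^{O(1)},$$
where $w_h$ is the average of the product along $Z$.

Expand the factor with $\omega=(1,\dots,1)$ as an average over $y$. Every other factor $D(x+\omega\cdot h)$ omits some $h_l$. Applying Cauchy–Schwarz once in each $h_l$ gives
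$$\mathbb E_{h^0,h^1}\,\mathbb E_{x,y}\prod_\omega w_{h^\omega}(x)\,F_y\Big(x+\sum_lh_l^{\omega_l}\Big)\ge\varepsilon^{O(1)},$$
where $h^\omega=(h_l^{\omega_l})_l$. The inner average is an instance of $\Lambda_G$ in which all functions outside $I\setminus\{k\}$ are $Z$-invariant.

By induction, for a proportion $\varepsilon^{O(1)}$ of $(h^0,h^1)$, the function $\prod_\omega f_i(\cdot+\sum_lh_l^{\omega_l})$ has $U^{s'}(G)$ norm at least $\varepsilon^{O(1)}$, where $s'=O(1)$. Averaging gives $\|f_i\|_{Z^{a-1},G^{b+s'}}\ge\varepsilon^{O(1)}$. ∎

### 4.3. Completing the proof

*Proof of Theorem 1.2.* Let $A\subseteq X=X_d(M)$ be free of density $\alpha>0$, with $\log M\ge(2/\alpha)^C$. Take $x_i=x+\gamma_i(y)$, with $x\in X$ and $y\in[R]$ uniform. These points satisfy the assumptions of Section 3.3. We have $\Lambda(1_A)=0$, and $\Lambda=2^d\Lambda_G$ for functions supported on $X$.

In Lemma 4.1, expand the Gowers norm and split $f_i$ into positive and negative parts at each nonzero vertex. This shows that the cube functions control $\Lambda$.

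Apply Lemma 3.3, expand each factor $1-E$ into cube functions, and apply Proposition 3.2. For some $K\ge K_0$, we obtain a free subset of $X_d(M')$ with
$$\text{density at least }\sqrt K\alpha,\qquad\log M'\ge K^{-C}\log M.$$
Constant factors have been absorbed into $K^{-C}$, using $K\ge K_0>1$.

Now start with a subset of $[N]$ of density $\delta$ with no nontrivial configuration. Averaging over $x_0$ gives a free subset of $X_d(\lfloor N^{1/2d}\rfloor)$ of density at least $\delta/3$. Iterate the step above. Densities are at most $1$, so the product of the values of $K$ is at most $9\delta^{-2}$. In particular the iteration stops, which it can do only because the condition on $M$ fails. Hence $\log N\le(2/\delta)^{O(1)}$. ∎

## 5. General families

We prove Theorem 1.3. Let $d$ be the largest degree of the $P_i$. Identify $x\in\mathbb Z^n$ with the polynomial $x_1\theta+\dots+x_n\theta^n$.

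For a nonzero integer $w$, call $A\subseteq X=X_n(M)$ *$w$-free* if there are no $x,y\in\theta\mathbb Z[\theta]$ such that all $x+P_i(y)$ lie in $A$ and the integers $P_i(y(w))$ are distinct. Suppose that $x_0,\theta'\in\theta\mathbb Z[\theta]$ and $\theta'(w)\ne0$. Then the preimage of a $w$-free set under $x\mapsto x_0+x(\theta')$ is $\theta'(w)$-free. Passing to a sub-box is the case $\theta'=b\theta$.

### 5.1. Local Gowers norm control

Let $n\ge d$ and $n_1=\lfloor n/d\rfloor$. Put $Y=X_{n_1}(\lfloor M^{1/2}\rfloor)$ and $Y'=X_{n_1}(\lfloor M^{1/4}\rfloor)$. Define
$$\Lambda(f_1,\dots,f_t)=\frac1{|X|}\sum_x\mathbb E_{y\in Y}\prod_if_i(x+P_i(y)).$$
The coefficient of $\theta^j$ in $P_i(y)$ is $O(n^dM^{j/2})$. So, when $M\ge(2n)^C$, the points $x+P_i(y)-P_1(y)$ with $x\in X$ satisfy the assumptions of Section 3.3. If $A$ is $w$-free, then $\Lambda(1_A)\ll M^{-1/2}$, because $y(w)$ takes each value with probability $O(M^{-1/2})$.

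Let $\mathcal L_r$ be the set of $\lambda\in\mathbb Z[\theta]$ of degree less than $d$, with coefficients in $[-r,r]$ and with $\lambda(w)\ne0$. Let $\mathcal E_r$ consist of the functions of the form (3.2), but with the $h_l$ independent and distributed as $\lambda_l(y-y')$. Here $\lambda_l\in\mathcal L_r$, and $y,y'$ are uniform in $Y'$.

**Lemma 5.1.** *There is $s=O(1)$ such that these families control $\Lambda$ at every level $\varepsilon\le1/2$ with $M\ge(n/\varepsilon)^C$.*

*Proof.* This is Bergelson's PET induction [B], run with short shifts in the direction $\theta$.

At each stage we have a finite set $\mathcal F$ of polynomials in $y$, vanishing at $y=0$, with coefficients in $\mathbb Z[h_1,h_2,\dots]$. To each is attached a $1$-bounded function whose support has size at most $|X|$. A marked member $P^*$ carries $f_i$. A change of variable in $x$ lets us subtract any member from all members. We do this so that $0\in\mathcal F$ and $P^*$ has maximal degree.

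Suppose that $\deg P^*\ge2$, and let $R=\lceil\varepsilon^{-C'}\rceil$ with $C'$ large. Shift $y$ by $m\theta$ for $m\in[R]$, at a cost $O(RM^{-1/2})$. Then apply Cauchy–Schwarz to remove the function attached to $0$. After another shift of $y$, the new set is
$$\{P(y),\ P(y+h)-P(h):P\in\mathcal F\setminus\{0\}\},$$
averaged over $h=(m-m')\theta$ with $m,m'\in[R]$. As formal polynomials, two of these coincide only when they come from the same linear $P$, and then we multiply their functions. In particular $P^*$ still carries $f_i$ alone. The set of leading terms is unchanged.

If the leading terms are not all equal, subtract a member of minimal degree whose leading term differs from that of $P^*$. If they are all equal, subtract a member $Q$ maximizing $\deg(P^*-Q)$. In both cases $P^*$ again has maximal degree. List the number of distinct leading coefficients in each degree, starting from the top. This vector has decreased lexicographically. So the process ends after $O(1)$ steps, with all members linear.

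Subtract $P^*$. The other members become $\lambda_l(h_1,h_2,\dots)y$, where the $\lambda_l$ are nonzero integer polynomials of degree less than $d$. Each $h_j$ has the form $m_j\theta$, and the probability that some $\lambda_l(m_1w,m_2w,\dots)$ vanishes is $O(1/R)$. We may therefore fix the $m_j$ so that $\lambda_1,\dots,\lambda_s\in\mathcal L_r$ with $r\le\varepsilon^{-O(1)}$, and
$$\Big|\frac1{|X|}\sum_x\mathbb E_{y\in Y}f_i(x)\prod_{l\le s}F_l(x+\lambda_ly)\Big|\ge\varepsilon^{O(1)}$$
for some $1$-bounded $F_l$.

Replace $y$ by $y-\sum y_l$ and $x$ by $x+\sum\lambda_ly_l$, where the $y_l$ are uniform in $Y'$. The error is $O(nM^{-1/4})$, and at most $2|X|$ values of $x$ contribute. The factor $F_l$ is now independent of $y_l$. Cauchy–Schwarz in each $y_l$ gives
$$\mathbb E_{x\in X}f_i(x)\,\mathbb E_h\prod_{\omega\ne0}f_i(x+\omega\cdot h)\ge\varepsilon^{O(1)},$$
with $h_l$ distributed as $\lambda_l(y-y')$. Split the factors into positive and negative parts. Allowing some $J_\omega=1$ makes $s$ independent of $i$. ∎

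### 5.2. Passing to a subring and completing the proof

**Proposition 5.2.** *Let $A\subseteq X_n(M)$ be $w$-free of density $\alpha>0$, with $n\ge(2/\alpha)^C$ and $\log M\ge n^C$. Then there are $K\ge K_0$, a nonzero integer $w'$, and a $w'$-free subset of some $X_{n'}(M')$ of density at least $\sqrt K\alpha$, where*
$$K^{-C}n\le n'\le n,\qquad\log M'\ge n^{-C}\log M.$$

*Proof.* Apply Lemmas 3.3 and 5.1, and expand the factors $1-E$. This gives $K\in[K_0,2/\alpha]$, an integer $r$ with $K\le r\le K^{O(1)}$, and $E_1,\dots,E_r\in\mathcal E_r$ with
$$\mathbb E_X(\alpha^{-1}1_A-K)E_1\cdots E_r\ge2^{-(s+2)r}.\tag{5.1}$$
Put
$$\theta'=\theta\prod_{\lambda\in\mathcal L_r}\lambda,\qquad n'=\lfloor n_1/\deg\theta'\rfloor,\qquad M_1=\lfloor M^{1/10}\rfloor.$$
Then $\theta'(w)\ne0$ and $\deg\theta'\le r^{O(1)}$. The product of the $\ell^1$ norms of the $\lambda\in\mathcal L_r$ is at most $\exp(r^{O(1)})\le M_1$.

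Let $x\in H_{n'}(M_1)$ and $\lambda\in\mathcal L_r$. Then $x(\theta')/\lambda$ lies in $\theta\mathbb Z[\theta]$ and has degree at most $n_1$. Since $\theta^j$ divides $\theta'^j/\lambda$, its coefficient of $\theta^i$ is at most $2nM^{i/5}$ in absolute value. Hence translation by $x(\theta')$ changes the law of $\lambda(y-y')$ by $O(n^2M^{-1/20})$ in total variation. The same holds for the uniform measure on $X$. These errors are negligible in (5.1).

We may thus add to each variable $h_l$, in each $E_j$, an independent shift $x(\theta')$ with $x$ uniform in $H_{n'}(M_1)$. We may likewise add to the point of $X$ a shift $x(\theta')$ with $x$ uniform in $X_{n'}(M_1)$. Now fix all the original variables so that the average does not decrease. We obtain a $\theta'(w)$-free set $A'\subseteq X_{n'}(M_1)$ and cube functions $E'_j$ with
$$\mathbb E_{X_{n'}(M_1)}(\alpha^{-1}1_{A'}-K)E_1'\cdots E_r'\ge2^{-(s+3)r}.$$
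Proposition 3.2 completes the proof. The value $K'\geq K$ that it gives is at most $\alpha^{-2}\le n$. ∎

*Proof of Theorem 1.3.* Let $A\subseteq[N]$ have density $\delta>0$ and no nontrivial configuration. Put $n=\lceil(6/\delta)^{3C}\rceil$, with $C$ as in Proposition 5.2, and $M=\lfloor N^{1/2n}\rfloor$. We may assume $\log N\geq n^2$. For some $x_0\in\mathbb Z$, the set $\{x\in X_n(M):x_0+x(1)\in A\}$ is $1$-free and has density at least $\delta/3$.

Iterate Proposition 5.2. The product of the values of $K$ is at most $9\delta^{-2}$, so the condition on the rank never fails. There are $O(\log(2/\delta))$ steps, and each divides $\log M$ by at most $n^C$. The condition on $M$ must eventually fail, so
$$\log N\le n^{O(\log(2/\delta))}=\exp\big(O(\log^2(2/\delta))\big).$$
This rearranges to $\delta\ll\exp(-c\sqrt{\log\log N})$. ∎

## Appendix A. Conventions regarding nilsequences

Filtered nilmanifolds, complexity, Lipschitz norms and the norms $C^\infty[N]$ are defined as in [AS, Appendix A]. Degrees are always bounded. The routine facts below are in [GT, Appendix A], and their dependence on the dimension is tracked in [L, Appendix B].

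We identify $G$ with its Lie algebra $\mathbb R^D$. After rescaling a Mal'cev basis and passing to a sublattice of controlled index, multiplication is an integer polynomial map of bounded degree with controlled coefficients, and $\Gamma=\mathbb Z^D$. Each $m\mathbb Z^D$ is then a subgroup. Connected subgroups are subspaces, and multiplication by a central element is addition. For a nilsequence of cost $q$ the following hold.

- Products of $q^{O(1)}$ such nilsequences have cost $q^{O(1)}$. The cost also remains $q^{O(1)}$ on passing to a rational subgroup or quotient of controlled height, to a lattice $m\mathbb Z^D$ with $m$ controlled, or to a left translate by a controlled element.
- Every element of such a subgroup $H$ is a controlled element of $H$ times an element of $H\cap m\mathbb Z^D$.
- For noticeable $\rho$, there is a partition of unity with a controlled number of members, controlled Lipschitz norms, and supports of diameter at most $\rho$.
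- Fejér summation along a central rational torus of controlled height approximates $\Phi$ uniformly, to any noticeable accuracy. It uses a controlled number of components, each with a frequency of controlled height, a controlled Lipschitz norm, and modulus at most $\|\Phi\|_\infty$.

A polynomial map to $\mathbb R^D$ of degree $k$ is a polynomial sequence for the filtration that repeats each term of the lower central series $k$ times. This is why filtrations need not be tracked in Lemmas 2.7 and 3.1.

**Theorem A.1** (Leng, Sah and Sawhney [LSS1, Theorem 1.2 and Lemma B.5]). *Fix $j\geq1$, and let $f:[N]\to\mathbb C$ be $1$-bounded. If $\|f\|_{U^{j+1}[N]}\ge e^{-q}$, then $f$ has noticeable correlation with a nilsequence of degree $j$ and cost $q^{O(1)}$. Conversely, if $f$ has correlation at least $e^{-q}$ with a nilsequence of degree $j$ and cost $q$, then $\|f\|_{U^{j+1}[N]}$ is noticeable.*

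**Theorem A.2** (Leng [L, Theorem 4]). *Let $\Phi(g(x)\Gamma)$ have bounded degree and cost $q$, with $G$ of step at most $j$. Suppose that $\Phi$ has a frequency $\zeta$ on $G_{(j)}$ of height at most $e^q$, that $N\ge\exp(q^C)$, and that $|\mathbb E_{x\in[N]}\Phi(g(x)\Gamma)|\ge e^{-q}$. Then there are at most $\dim G$ horizontal characters $\eta_i:G\to\mathbb R$ of controlled height such that each $\|\eta_i\circ g\|_{C^\infty[N]}$ is controlled, and $\zeta$ vanishes on all $j$-fold commutators of elements of $\bigcap_i\ker\eta_i$.*
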